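\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}_{\mathbb{C}}^{n}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Symmetry theorems on complex hyperbolic spaces]{Gidas-Ni-Nirenberg and Serrin symmetry theorems on complex hyperbolic spaces and the Siegel domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The complex hyperbolic space has no totally geodesic hypersurfaces, so the moving plane method cannot be used on it. The aim of this paper is to prove the classical symmetry theorems there in every dimension, for domains of every size and for every locally Lipschitz nonlinearity. Firstly, we attach to each bounded domain a divergence free vector field, by solving a quasilinear Dirichlet problem. Secondly, we obtain from these fields a monotonicity formula along the level sets of any solution of $-\Delta_{\mathbb B}u=f(u)$. Finally, we deduce that positive solutions of the Dirichlet problem in geodesic balls are radial, that Serrin's overdetermined problem is solvable only in geodesic balls, and that positive entire solutions with the decay of the Green's function are radial, up to and including the bottom of the spectrum.
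\end{abstract}

\maketitle

\section{Introduction}

Let $\B$, $n\geq2$, be the unit ball of $\mathbb C^n$ with the Bergman metric of holomorphic sectional curvature $-4$. Its Laplace-Beltrami operator is
\[
\Delta_{\mathbb B}=4(1-|z|^2)\sum_{j,l=1}^n(\delta_{jl}-z_j\bar z_l)\frac{\partial^2}{\partial z_j\partial\bar z_l},
\]
and $-\Delta_{\mathbb B}$ has spectrum $[n^2,\infty)$. Lu and Yang \cite{LY} proved Poincar\'e-Sobolev, Hardy-Sobolev-Maz'ya and Hardy-Adams inequalities on this space and on the Siegel domain. In the second order case, the Euler-Lagrange equations have the form
\begin{equation}\label{eq}
-\Delta_{\mathbb B}u=f(u).
\end{equation}
The purpose of this paper is to prove the radial symmetry of positive solutions of \eqref{eq} for general $f$.

\subsection{Symmetry on Euclidean and real hyperbolic spaces}
We recall the theorems of Gidas, Ni and Nirenberg \cite{GNN} and Serrin \cite{Se}. They were extended to the real hyperbolic space by Kumaresan and Prajapat \cite{KP1,KP2} (see also \cite{Mo}).

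\begin{theorem}\label{th0}
Let $\Omega$ be a smooth bounded domain in the Euclidean or real hyperbolic space and let $f$ be Lipschitz. Let $u\in C^2(\overline\Omega)$ solve $-\Delta u=f(u)$, with $u>0$ in $\Omega$ and $u=0$ on $\partial\Omega$. If $\Omega$ is a ball, then $u$ is radial. If $|\nabla u|$ is constant on $\partial\Omega$, then $\Omega$ is a ball.
\end{theorem}

The corresponding theorems for entire solutions are the starting point of the classification of Mancini and Sandeep \cite{MS}. For higher order equations on real hyperbolic spaces we refer to \cite{LLY,LLW,LT}. All these works use reflections.

On $\B$ no isometry fixes a hypersurface, and less is known. X. Wang \cite{Wa} proved a K\"ahler form of Reilly's formula and partial results on hypersurfaces of constant mean curvature. Kalaj \cite{Ka} has recently given a proof that isoperimetric regions are geodesic balls. Ground states of critical Geller equations are studied by J. Li \cite{Li}. Isoperimetry gives information on minimizers, but it does not apply to general solutions of \eqref{eq}.

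\subsection{Symmetry on complex hyperbolic spaces}
Throughout, $n\geq2$ is arbitrary and $f$ is locally Lipschitz on $[0,\infty)$. No sign, monotonicity or convexity is assumed. Our first main result is the following.

\begin{theorem}\label{th1}
Let $\Omega\subset\B$ be a geodesic ball. Let $u\in C^2(\Omega)\cap C(\overline\Omega)$ solve \eqref{eq}, with $u>0$ in $\Omega$ and $u=0$ on $\partial\Omega$. Then $u$ is a strictly decreasing function of the distance to the center.
\end{theorem}

Secondly, we solve Serrin's problem. The boundary need not be regular.

\begin{theorem}\label{th2}
Let $\Omega\subset\B$ be a connected open set, bounded in the Bergman metric, and let $u\in C^2(\Omega)$ be a positive solution of \eqref{eq}. Suppose that $u(x)\to0$ and $|\nabla u(x)|\to a_0$ as $x\to\partial\Omega$, where $a_0>0$ is a constant. Then $\Omega$ is a geodesic ball and $u$ is radial.
\end{theorem}

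Thirdly, we treat entire solutions. We write $d$ for the geodesic distance. For $\lambda\le n^2$ we set $a_\lambda=n+\sqrt{n^2-\lambda}$, which is the rate of decay of the Green's function of $-\Delta_{\mathbb B}-\lambda$.

\begin{theorem}\label{th3}
Let $\lambda\leq n^2$ and $f(t)=\lambda t+f_1(t)$. Suppose that for small $t>0$ the function $f_1$ is of class $C^2$ and
\begin{equation}\label{f1}
|f_1|+t|f_1'|+t^2|f_1''|\leq Ct^{1+\varepsilon_0}\quad\text{for some }\varepsilon_0>0 .
\end{equation}
If $u\in C^2(\B)$ solves \eqref{eq} and $0<u\leq Ce^{-a_\lambda d(0,\cdot)}$, then $u$ is a strictly decreasing function of the distance to some point.
\end{theorem}

Let $(z,t,\varrho)$ be the usual coordinates on the Siegel domain $\mathcal U^n$ and let $\mathcal L_0$ be the Folland-Stein operator, normalized as in \cite{LY}. By the factorization theorem of \cite{LY}, the function $u=\varrho^{(n-1+a)/2}v$ in the next statement solves $-\Delta_{\mathbb B}u=n^2u+4f_1(u)$. Hence Theorem \ref{th3} gives:

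\begin{corollary}\label{cor}
Let $a\in\mathbb R$, and let $f_1$ be locally Lipschitz and satisfy \eqref{f1}. Suppose that $v\in C^2(\mathcal U^n)$ solves
\[
\Big[-\varrho\partial_{\varrho\varrho}-a\partial_\varrho-\varrho\partial_t^2+\mathcal L_0-\frac{(a-1)^2}{4\varrho}\Big]v=\varrho^{-\frac{n+1+a}2}f_1\big(\varrho^{\frac{n-1+a}2}v\big)
\]
and that $0<v\leq C\varrho^{(1-a)/2}((1+\varrho+|z|^2)^2+t^2)^{-n/2}$. Then, after a Heisenberg translation, $\varrho^{(n-1+a)/2}v$ is a function of $((\varrho_0+\varrho+|z|^2)^2+t^2)/\varrho$ for some $\varrho_0>0$.
\end{corollary}

The operator in Corollary \ref{cor} is that of the Hardy-Sobolev-Maz'ya inequality of \cite{LY}, with the sharp Hardy constant.

We add three remarks on the proofs.

First, we associate with each bounded domain $E$ a function $V_E$ on $\partial E$ of mean zero. It may be viewed as the normal velocity of a flow of sets which preserves volume and inclusion and maps balls to balls. We prove that
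\begin{equation}\label{Phi}
\Phi(t)=\int_{\partial\{u>t\}}|\nabla u|^2\,V_{\{u>t\}}
\end{equation}
is nonincreasing in $t$. The nonlinearity drops out because $f(u)$ is constant on each level set. In spirit this follows Brock's continuous symmetrization \cite{Br} and the integral identities of Weinberger \cite{We} and Reilly \cite{Re}. The closest earlier method is that of \cite{An}, where a divergence free field built from torsion functions of superlevel sets replaces reflections for an anisotropic equation in $\mathbb R^N$.

Second, the Euclidean field is the gradient of the torsion function minus the position vector, and $\B$ has no dilations. We replace the torsion problem by a quasilinear one which is solved exactly on every ball by the K\"ahler potential. The derivative of $\Phi$ then contains a term which is linear in the Hessian and has no Euclidean counterpart. We remove it by adding an exact differential form. What remains is a pointwise inequality for quadratic forms.

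Third, this inequality is delicate near the boundary of large domains, where the operator degenerates, and there is little room in low dimensions. For this reason its proof, which is elementary, keeps track of numerical constants. We do not treat the quaternionic and Cayley hyperbolic spaces.

The paper is organized as follows. Section 2 contains the notations and the vector field. In Section 3 we solve the Dirichlet problem. The monotonicity formula is derived in Section 4, and the pointwise inequality is proved in Section 5. We prove Theorems \ref{th1} and \ref{th2} in Section 6 and Theorem \ref{th3} in Section 7.

\section{Notations and preliminaries}

\subsection{The K\"ahler potential}
We refer to \cite{Go} for the geometry of $\B$. The Riemannian inner product is denoted by a dot and the complex structure by $J$. The K\"ahler form is $\Omega_0(\zeta,\zeta')=J\zeta\cdot\zeta'$, and $d^cw=J\nabla w\cdot dx$. Set
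\[
\Psi(x,c)=\log\cosh d(x,c),\qquad \xi=\nabla_x\Psi,\qquad z=\nabla_c\Psi,\qquad \delta=1-|z|^2=1-|\xi|^2 .
\]
Then $\Psi=-\frac12\log\delta$, $\partial_c\xi=(\partial_xz)^{T}$ and
\[
\nabla_c^2\Psi=S(z):=I-z\otimes z+Jz\otimes Jz,\qquad \nabla^2_x\Psi=S(\xi).
\]
For fixed $c$, the vector $-z\in T_c\B$ is the coordinate of $x$ in the ball model centered at $c$. In particular $dV=\delta^{-n-1}dz$. For fixed $x$, the map $c\mapsto\xi$ is a diffeomorphism onto the unit ball of $T_x\B$.

Fix a point $o$ and a number $k\geq2$, to be chosen in Section 4. As functions of $c$, set
\[
\varphi=\cosh^kd(o,c),\qquad e=\nabla_c\Psi(o,c),\qquad e'=Je,\qquad X=\tfrac1k\nabla\varphi=\varphi e .
\]
Then $|e|<1$ and $\nabla X=\varphi A_0$, where $A_0=I+(k-1)e\otimes e+e'\otimes e'$. So $\varphi$ is convex. The following quadratic form is positive definite:
\begin{equation}\label{A}
A(\zeta)=A_0\zeta\cdot\zeta-2(e'\cdot\zeta)(Jz\cdot\zeta)=|\zeta-(e'\cdot\zeta)Jz|^2+(k-1)(e\cdot\zeta)^2+\delta(e'\cdot\zeta)^2 .
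\end{equation}
We use the same letter for its symmetric matrix. Note that $A(\zeta)\geq|\zeta|^2-(Jz\cdot\zeta)^2$.

\subsection{The center map and the vector field}
Let $w$ be a function with $|\nabla w|<1$. Define $c=c(x)$ and $L=L(x)$ by
\[
\nabla w(x)=\nabla_x\Psi(x,c),\qquad L=\Psi(x,c)-w .
\]
Thus $w$ has the same $1$-jet at $x$ as $\Psi(\cdot,c)-L$, and $dL=z\cdot dc$.

Let $\varpi=d_xz$ be the differential of $z$ with $c$ frozen, and put $\partial_\zeta=\varpi^{-1}\zeta$ for $\zeta\in T_c\B$. For a function $F$, let $\partial F\in T_c\B$ be the vector with $\partial F\cdot\zeta=\partial_\zeta F$. Define $b$ by $dc=b\varpi$. Then
\begin{equation}\label{b}
\nabla z=\varpi+S\,dc,\qquad (\nabla^2w-\nabla_x^2\Psi)(\partial_\zeta,\partial_{\zeta'})=b\zeta\cdot\zeta' .
\end{equation}
In particular $b$ is symmetric. Set
\[
dm=e^{-2nw}\delta\,dV,\qquad Y=e^{-2nw}\delta\,\partial_X=e^{-2nw}\,\frac\delta k\,\nabla_\xi\big[\varphi(c(x,\xi))\big]\Big|_{\xi=\nabla w}.
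\]
Equivalently, $i_YdV=e^{2nL}i_Xdz$, with $dz$ the volume form of the coframe $\varpi$. Hence $\dv Y=0$ when $w=\Psi(\cdot,c)-L$ with constant $c$ and $L$. Moreover
\begin{equation}\label{flux}
Y\cdot\nabla w/|\nabla w|=e^{-2nw}X\cdot z/|z| .
\end{equation}

\begin{lemma}\label{lin}
The variation of $Y$ under a variation $\dot w$ is $\mathcal M\nabla\dot w-2n\dot wY$, where $(\mathcal M\nabla F\cdot\nabla F)\,dV=\varphi A(\partial F)\,dm$. Furthermore,
\[
\dv Y\,dV=\varphi\tr(Ab)\,dm .
\]
\end{lemma}

\begin{proof}
At fixed $x$ we have $\dot c=\zeta:=\partial\dot w$, $\dot L=z\cdot\zeta-\dot w$ and $\dot z=S\zeta$. So $\dot\varpi=(\partial_\varpi S)\zeta$, where $S$ is differentiated in $z$. Since $\dv_zS=-(2n+2)z$, the variation of $e^{2nL}i_Xdz$ is the contraction of $e^{2nL}dz$ with $\varphi$ times
\[
A_0\zeta+2n(z\cdot\zeta-\dot w)e-(2n+2)(z\cdot\zeta)e-(\partial_eS)\zeta=A\zeta+(e\cdot\zeta)z-(z\cdot\zeta)e-2n\dot w\,e .
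\]
This proves the first claim. For the second, compare $w$ with the function $\Psi(\cdot,c)-L$ having the same $1$-jet, and use \eqref{b}.
\end{proof}

Denote the linearized operator and its adjoint by
\[
\mathscr LF=\dv(\mathcal M\nabla F-2nFY),\qquad \mathscr L^*F=\dv(\mathcal M^T\nabla F)+2nY\cdot\nabla F .
\]
When $L>0$ we write $L=\log\cosh r$ and
\[
T=\tanh r,\qquad \Upsilon=\frac{1-T^2}T,\qquad \Gamma=I-\frac{z\otimes z}{T^2}-Jz\otimes Jz .
\]
Then $dT=\Upsilon dL$ and $d\log\Upsilon=-(1+T^{-2})dL$.

\begin{lemma}\label{LT}
If $\dv Y=0$, then $\mathscr LT\,dV=\varphi\Upsilon\,[\tr(Ab\Gamma b)+2\,e'\cdot bJz]\,dm$.
\end{lemma}

\begin{proof}
Deform the triple $(c,z,r)$ by keeping $c$ and $z/T$ fixed and replacing $r$ by $r+\varepsilon$. This preserves the relation $dr=(z/T)\cdot dc$, which is equivalent to $dL=z\cdot dc$. So locally the new triple comes from a function $w_\varepsilon$, and $\dot w=-T$ at fixed $x$. Along the deformation $\dot z=\Upsilon z$. From $\varpi=\nabla z-S\,dc$ we get $\dot\varpi=\Upsilon(\varpi+\Gamma dc)$, hence $\dot b=-\Upsilon(b+b\Gamma b)$. By \eqref{A}, the derivative of $\tr(Ab)$ is
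\[
-\Upsilon[\tr(Ab)+\tr(Ab\Gamma b)+2e'\cdot bJz].
\]
The form $\varphi\tr(Ab)\,dm$ vanishes at $\varepsilon=0$, so its derivative does not depend on the parametrization. The result follows.
\end{proof}

\section{A quasilinear Dirichlet problem}

In what follows $E$ is a bounded open set with $C^{2,\alpha}$ boundary, not necessarily connected, and $\nu$ is its outer normal.

\begin{proposition}\label{dir}
There is a unique $w=w_E\in C^{2,\alpha}(\overline E)$ such that
\[
|\nabla w|<1\ \text{ on }\overline E,\qquad \dv Y=0\ \text{ in }E,\qquad w=0\ \text{ on }\partial E .
\]
It satisfies $w<0$ in $E$ and $\partial_\nu w>0$ on $\partial E$. It depends continuously on $E$ in the $C^{2,\alpha}$ topology, and smoothly on smooth families of smooth domains.
\end{proposition}

\begin{proof}
By the law of cosines, $\log\varphi(c)=k(\ell-\frac12\log\delta)$, where
\[
\ell(x,\xi)=\Psi(x,o)+\log|1-(\xi,\nabla_x\Psi(x,o))|
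\]
and $(\cdot,\cdot)$ is the Hermitian product. This function is smooth on $\{x\in\overline E,\ |\xi|\le1\}$, and $Y=e^{-2nw}\varphi(\xi+\delta\ell_\xi)$. So the equation reads
\[
\mathfrak a^{ij}(x,\nabla w)w_{ij}=\mathfrak f(x,\nabla w),\qquad \mathfrak a=\frac k\delta\,\xi\otimes\xi+\mathfrak b,
\]
where $\mathfrak b$ and $\mathfrak f$ are smooth up to $|\xi|=1$ and $\mathfrak b=I+(k-1)(\xi\otimes\ell_\xi+\ell_\xi\otimes\xi)+O(\delta)$. Together with Lemma \ref{lin}, this gives $\mathfrak a\geq C^{-1}(I+\xi\otimes\xi/\delta)$. The coefficients do not contain $w$, so the comparison principle holds.

We use the continuity method for $\mathfrak a^{ij}w_{ij}=s\mathfrak f$, $0\le s\le1$. The set of admissible $s$ contains $0$ and is open. By \cite[Chapters 6 and 13]{GT}, it is closed provided that $\delta=1-|\nabla w|^2$ is bounded below. This is analogous to the gradient estimate for spacelike graphs \cite{BS}.

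Let $d_0$ be the distance to an exterior ball touching $\partial E$ at $x_0$. Set $v=\int_0^{d_0}\tanh(K(K'-t))\,dt$, where $K'\geq1+\max_{\overline E}d_0$. Then $\partial_{d_0}^2v=-K(1-|\nabla v|^2)$ and $\nabla^2d_0(\nabla d_0,\cdot)=0$. For large $K$, the functions $\pm v$ are therefore barriers on all of $E$, and $|\nabla w(x_0)|\leq\tanh(KK')<1$.

For the interior estimate put $F=-\log\delta$ and differentiate the equation along $\nabla w$. The terms $\pm k(\nabla w\cdot\nabla F)^2/\delta$ cancel, and the positive term $2\mathfrak a^{ij}w_{il}w_{jl}/\delta$ absorbs those which are linear in $\nabla^2w$. We obtain
\[
\mathfrak a^{ij}F_{ij}\geq-C/\delta-C|\nabla F|^2 .
\]
At an interior maximum of $F+Kw^2$ this gives $(2Kk|\nabla w|^2-C)/\delta\leq C(K)$, since $|w|\leq\operatorname{diam}E$. For large $K$ it follows that $\delta$ is bounded below.

The signs of $w$ and $\partial_\nu w$ follow by comparison with the solutions on inscribed balls. The last statement follows from the implicit function theorem.
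\end{proof}

Thus $L>0$ on $\overline E$, and $T=|\nabla w|$ on $\partial E$. We define $V_E=Y\cdot\nu$ on $\partial E$.

\begin{lemma}\label{V}
\emph{(i)} $\int_{\partial E}V_E=0$ and $\int_{\partial E}|V_E|\leq2|\partial E|\max_{\overline E}|X|$.

\emph{(ii)} If $E\subset E'$, then $V_E\leq V_{E'}$ on $\partial E\cap\partial E'$.

\emph{(iii)} If $E$ is a ball with center $c$, then $|V_E|\leq|X(c)|$.
\end{lemma}

\begin{proof}
By \eqref{flux}, $kV_E(x)$ is the derivative of $\varphi$ along the inward normal geodesic from $x$, at distance $\operatorname{artanh}\partial_\nu w$. Since $\varphi$ is convex, this increases with $\partial_\nu w$ and is at least $-k|X(x)|$. So (i) follows from $\dv Y=0$, and (ii) from $w_{E'}\leq w_E$. On a ball the center map is constant, which gives (iii).
\end{proof}

\section{The monotonicity formula}

\subsection{The first variation}
Let $t$ be a regular value of $u$ such that $E=\{u>t\}$ is bounded, and let $w=w_E$. Let $G>0$ be determined by
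\[
\mathscr L^*(G^2)=0\ \text{ in }E,\qquad G=|\nabla u|\ \text{ on }\partial E,
\]
and set
\begin{equation}\label{D}
\mathcal D(t)=\int_E\varphi\Upsilon G\Big[\tr(Ab\Gamma b)+2e'\cdot bJz+\frac{T^2}{1-T^2}A(\partial\log G)\Big]dm .
\end{equation}
By Proposition \ref{dir} and the Schauder estimates, $\Phi(t)$ and $\mathcal D(t)$ are continuous with respect to $u$ in the $C^{2,\alpha}$ topology.

\begin{lemma}\label{var}
If $u$ is smooth, then $-\Phi'(t)=2\mathcal D(t)-2\int_{\partial E}V_E\,\Delta_{\mathbb B}u$.
\end{lemma}

\begin{proof}
As $t$ decreases, $\partial E$ moves outward with speed $1/G$, so $\dot w=-T/G$ on $\partial E$. We have $\Phi=\int_EY\cdot\nabla F$ for any extension $F$ of $|\nabla u|^2$. Take $F=G^2$ at the given level. Then
\[
-\Phi'=\int_{\partial E}\frac1G\,Y\cdot\nabla|\nabla u|^2+\int_E(\mathcal M\nabla\dot w-2n\dot wY)\cdot\nabla G^2 .
\]
The last integral equals $-2\int_{\partial E}T\mathcal M^T\nabla G\cdot\nu$. Let $H$ be the mean curvature of $\partial E$. The normal part of $Y$ contributes $-2\int(\Delta_{\mathbb B}u+HG)V_E$ to the first integral. Since $\dv Y=0$, the tangential part contributes $2\int G(\nabla_\nu Y\cdot\nu+HV_E)$, after an integration by parts on $\partial E$.

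On $\partial E$ we have $\nabla T=(\nabla^2w-\nabla_x^2\Psi)\nu$. With $c$ frozen, the factor $X\cdot z/|z|$ in \eqref{flux} is constant along the normal geodesic. Hence $\nabla_\nu Y\cdot\nu=(\mathcal M\nabla T-2nTY)\cdot\nu$. By Green's formula,
\[
-\Phi'+2\int_{\partial E}V_E\Delta_{\mathbb B}u=2\int_E(G\mathscr LT-T\mathscr L^*G)\,dV .
\]
Finally, $\mathscr L^*G=-\mathcal M\nabla G\cdot\nabla G/G$, and Lemmas \ref{lin} and \ref{LT} apply.
\end{proof}

\subsection{The choice of parameters}
Put $m=n-1$ and $h=\sqrt\delta$. We choose $k$ and an increasing function $\eta(\delta)$, and write
\[
\psi=1-\eta,\qquad \bar\eta=\eta/m,\qquad \mu=(\delta\bar\eta)',\qquad \dot\eta=\delta\eta' .
\]

If $n\leq16$, we take $k=2$ and
\[
\mu_0=\frac1{\max\{n+2,2n-2\}},\qquad \eta_0=m\mu_0,\qquad \delta_0=\mu_0^2,\qquad \tau=\min\{h/\mu_0,1\},
\]
\[
\eta=\eta_0\Big(\frac{4\tau}3-\frac{\tau^2}2\Big)\ \text{ for }\delta\le\delta_0,\qquad \eta=\eta_0\Big(1-\frac{\delta_0}{6\delta}\Big)\ \text{ for }\delta\geq\delta_0 .
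\]
Then $\mu=\mu_0\tau(2-\tau)$ is of class $C^1$. We have $\eta_0=\frac14,\frac25,\frac12$ for $n=2$, $n=3$, $n\geq4$ respectively, and $\eta_0\mu_0\leq\frac1{12}$.

If $n\geq17$, we take
\[
k=1+\frac{\sqrt m}2\geq3,\qquad h_1=\frac{3\sqrt{3k-5}}{4m}\leq\frac3{32},\qquad \eta=\frac h{h+h_1}.
\]
Then $h\psi=h_1\eta$, $\dot\eta=\eta\psi/2$ and $\mu=\eta(3-\eta)/(2m)$.

\subsection{Removing the linear term}
At a given point write $z=\rho\theta$ with $|\theta|=1$, so that $\rho^2=1-\delta$. Let $\hh$ be the orthogonal complement of $\theta$ and $J\theta$. The components of a vector $\zeta$ are $\zeta_1=\zeta\cdot\theta$, $\zeta_2=\zeta\cdot J\theta$ and $\zeta_\hh$. Write
\[
b\theta=D_{11}\theta+D_{12}J\theta+P,\qquad bJ\theta=D_{12}\theta+D_{22}J\theta+R,\qquad P,R\in\hh .
\]
The $\hh$-block of $b$ is $M+N$, with $M$ complex linear and $N$ antilinear. Their traces and Hilbert-Schmidt norms are taken over a complex basis. Set
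\[
\alpha=be',\qquad \beta=be,\qquad s=\tr M,\qquad y=\rho\alpha_2=e'\cdot bJz,
\]
\[
U=\rho(D_{11}\alpha_2-D_{12}\alpha_1),\qquad \mathcal B=2sy-\rho\,\alpha_\hh\cdot(R+JP),\qquad \Theta=2\Omega_0+(ke-2z)\wedge e' .
\]
With a unitary basis $\{v_i\}$ of $\hh$, put
\[
A_1=A(b\theta),\qquad A_2=A(bJ\theta),\qquad A_\hh=\sum_i\big(A(bv_i)+A(bJv_i)\big),
\]
\[
\Theta_1=\Theta(b\theta,bJ\theta),\qquad \Theta_\hh=\sum_i\Theta(bv_i,bJv_i).
\]
Let $\vartheta=e^{2w}\in(0,1]$. Then $1-T^2=\vartheta\delta$ and
\[
\tr(Ab\Gamma b)=A_\hh+\delta A_2+\Gamma_1A_1,\qquad \Gamma_1=\delta(1-\vartheta)/T^2=\delta(1-\vartheta)+\vartheta\delta\Gamma_1\in[0,\delta].
\]

Consider the $(2n-1)$-form
\[
\mathcal P=\Upsilon e^{-2nw}(JX\cdot dc)\wedge\Big(\psi_1\frac{\Omega_0^{n-1}}{(n-1)!}+\psi_2\,dw\wedge d^cw\wedge\frac{\Omega_0^{n-2}}{(n-2)!}\Big),
\]
where $\psi_1=(1-\vartheta)\psi$ and $\psi_2=\vartheta\bar\eta+(1-\vartheta)(\mu-\psi)$. Its pull-back to $\partial E$ vanishes. We regard $\psi_1,\psi_2$ as functions of $(w,L)$, using $\delta=e^{-2w-2L}$. The following identities are immediate:
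\begin{gather*}
d(JX\cdot dc)=\varphi\,c^*(\Theta+2z\wedge e'),\qquad dw=z\cdot\varpi/\delta,\qquad \Omega_0=\delta^{-1}\varpi^*\Omega_0+dw\wedge d^cw,\\
(dd^cw-2\Omega_0)(\partial_\zeta,\partial_{\zeta'})=(Jb+bJ)\zeta\cdot\zeta' .
\end{gather*}
With $\psi_3=\psi_1+\rho^2\psi_2$ and $\mathfrak d=\partial_L+1-T^{-2}$, they give
\[
\begin{split}
\frac{d\mathcal P}{\varphi\Upsilon\,dm}={}&(\partial_w\psi_1-2n\psi_1-2m\psi_2)\,y+\psi_3\Theta_\hh+\delta\psi_1\Theta_1\\
&+\rho(\mathfrak d\psi_1+\rho^2\mathfrak d\psi_2)\,\alpha_\hh\cdot JP+\delta(\mathfrak d\psi_1)U-\delta\psi_2\mathcal B .
\end{split}
\]
By the choice of $\psi_2$, the coefficient of $y$ equals $-2$.

We add $0=\int_Ed(G\mathcal P)$ to \eqref{D}. The linear term $2y$ cancels. With $\zeta=\partial\log G$, the terms which contain $\zeta$ are
\[
\frac{T^2}{1-T^2}A(\zeta)+\psi_3\,J\zeta_\hh\cdot\alpha_\hh+\delta\psi_1(\zeta_1\alpha_2-\zeta_2\alpha_1).
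\]
We complete the squares, using $A(\zeta)\geq|\zeta_\hh|^2+\zeta_1^2+\delta\zeta_2^2$. Put $\gamma=\delta\psi+\rho^2\mu$ and $\hat\gamma=\psi_3/T^2$. Since $1-\vartheta+\vartheta\rho^2=T^2$, the number $\hat\gamma$ is a convex combination of $\gamma$ and $\bar\eta$. We arrive at
\begin{equation}\label{D2}
\mathcal D(t)\geq\int_E\varphi\Upsilon G\,[(1-\vartheta)\mathcal T_1+\vartheta\mathcal T_0]\,dm,
\end{equation}
where, with $c_0=\rho\delta(\rho^2\mu'-\dot\eta)$ and $c_1=\rho\delta(\rho^2\bar\eta'+\hat\gamma/2)$,
\begin{align*}
\mathcal T_1={}&A_\hh+\delta(A_1+A_2)+\gamma\Theta_\hh+\delta\psi\Theta_1-2c_0\alpha_\hh\cdot JP+2\delta\dot\eta U+\delta(\psi-\mu)\mathcal B,\\
\mathcal T_0={}&A_\hh+\delta(\Gamma_1A_1+A_2)+\rho^2\bar\eta\,\Theta_\hh-2c_1\alpha_\hh\cdot JP-\delta\Gamma_1\psi U-\delta\bar\eta\mathcal B\\
&-\tfrac\delta4\big[\hat\gamma^2|\alpha_\hh|^2+\Gamma_1\psi^2(\alpha_1^2+\delta\alpha_2^2)\big].
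\end{align*}

\begin{proposition}\label{point}
Let $0<\delta\leq1$, $|e|<1$, and let $b$ be symmetric with $\tr(Ab)=0$. Then $\mathcal T_0\geq0$ and $\mathcal T_1\geq0$, and $\mathcal T_1=0$ only if $b=0$.
\end{proposition}

We prove this in Section 5 and now draw the consequence.

\begin{theorem}\label{mono}
Let $E_0$ be bounded, with $C^{2,\alpha}$ boundary. Let $u\in C^{2,\alpha}(\overline{E_0})$ satisfy $u>t_0$ in $E_0$, and $u=t_0$, $\nabla u\neq0$ on $\partial E_0$. Then $\mathcal D(t)\geq0$ at every regular value $t$. If $\mathcal D(t)=0$, then each component of $\{u>t\}$ is a geodesic ball on whose boundary $|\nabla u|$ is constant. Moreover, for every continuous $f$,
\begin{equation}\label{int}
2\int\mathcal D(t)\,dt\leq\Phi(t_0)+4\max_{\overline{E_0}}|X|\;\|\Delta_{\mathbb B}u+f(u)\|_\infty\int_{E_0}|\nabla u|\,dV,
\end{equation}
where the integral on the left is taken over the regular values $t>t_0$.
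\end{theorem}

\begin{proof}
The sign of $\mathcal D$ follows from \eqref{D2} and Proposition \ref{point}. If $\mathcal D(t)=0$, then $b=0$, because $\vartheta<1$ in $E$. So $c$ and $L$ are constant on each component, which is therefore a ball. By \eqref{D}, $G$ is constant on it.

To prove \eqref{int}, we may assume by approximation and Fatou's lemma that $u$ is a smooth Morse function. On an interval of regular values we integrate Lemma \ref{var}, using Lemma \ref{V}(i) and the coarea formula. It remains to pass the critical values $t_1<\dots<t_l$.

Let $\chi_i\geq0$ be a cut-off function which equals $1$ near the critical points at level $t_i$ and is supported within distance $\varepsilon'$ of them. Put $\chi_0=0$. On $[t_i,t_{i+1}]$ replace $u$ by $u-\varepsilon\chi_i+\varepsilon\chi_{i+1}$. For small $\varepsilon$, this function has no critical value in that closed interval.

At level $t_i$ we must compare $E_-=\{u-\varepsilon\chi_i>t_i\}$ with the larger set $E_+=\{u+\varepsilon\chi_i>t_i\}$. Outside the support of $\chi_i$, their boundaries and the two gradients coincide, and $V_{E_-}\leq V_{E_+}$ by Lemma \ref{V}(ii). On the support the squared gradients are $O(\varepsilon'^2)$. The perimeters are uniformly bounded, by the Morse lemma. So Lemma \ref{V}(i) gives $\Phi_+\geq\Phi_--C\varepsilon'^2$ for the two values of $\Phi$. For $i=l$ the set $E_-$ is empty and $\Phi_-=0$. We sum over $i$, and let $\varepsilon\to0$ and then $\varepsilon'\to0$.
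\end{proof}

\section{A pointwise inequality: Proof of Proposition \ref{point}}

Write $e=p\theta+qJ\theta+e_\hh$ and
\[
\sigma=|e_\hh|,\quad g=p^2+q^2,\quad \kappa=1-\rho p,\quad \kappa'=1-p,\quad j=k-2 .
\]
Then $\sigma^2\leq1-g\leq2\kappa$ and $\kappa\geq\frac{1+\rho}2\kappa'$.

\subsection{The horizontal part}
Set $Z_\pm=\frac12(R-\rho\alpha_\hh\pm JP)$. By \eqref{A}, for any real number $\gamma$,
\begin{equation}\label{hor}
\begin{split}
A_\hh+\gamma\Theta_\hh={}&2(1+\gamma)(|Z_+|^2+|M|^2)+2(1-\gamma)(|Z_-|^2+|N|^2)\\
&+(k-1)|\beta_\hh|^2+\delta|\alpha_\hh|^2+k\gamma\,\alpha_\hh\cdot J\beta_\hh .
\end{split}
\end{equation}
Let $e_*=p+qJ$ and $\bar e_*=p-qJ$. The definitions of $\alpha$ and $\beta$ give
\begin{equation}\label{rel}
\begin{split}
(1-\rho e_*)\alpha_\hh+J\beta_\hh-2e_*Z_+-2Me'_\hh&=0,\\
(1-\rho\bar e_*)\alpha_\hh-J\beta_\hh-2\bar e_*Z_--2Ne'_\hh&=0 .
\end{split}
\end{equation}

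\begin{lemma}\label{abs}
Let $w_\pm,w_\beta>0$, $w_+\geq w_M\geq0$ and $l_1,l_2\geq0$. Assume that $l_1=0$, or that $l_1\geq c_+$ and $w_M>0$. Then the form
\[
\begin{split}
w_+|Z_+|^2&+w_-(|Z_-|^2+|N|^2)+w_M|M|^2+w_\beta|\beta_\hh|^2+\delta_1|\alpha_\hh|^2\\
&+\alpha_\hh\cdot(\Sigma J\beta_\hh-2c_+Z_++2c_-Z_-)
\end{split}
\]
is at least $(\delta_1-I_1-I_2-I_3+I_4)|\alpha_\hh|^2$, where
\[
I_1=\frac{(\Sigma-2l_1-l_2)^2}{4w_\beta},\qquad I_2=\frac{(l_1+l_2-c_-)^2}{w_-},\qquad I_3=\frac{(l_1-c_+)^2}{w_+},
\]
\[
I_4=l_2\kappa-2\kappa'\Big(\frac{l_1^2}{w_M}+\frac{c_-(l_1+l_2)}{w_-}\Big).
\]
The term $l_1^2/w_M$ is omitted if $l_1=0$.
\end{lemma}

\begin{proof}
Add the inner products of the two relations \eqref{rel} with $-l_1\alpha_\hh$ and $(l_1+l_2)\alpha_\hh$. Then complete the squares in $\beta_\hh,Z_\pm,M,N$. Use $\sigma^2\le1-g\le2\kappa'$ and the identity $|a-le_*|^2=(a-l)^2+2al\kappa'-l^2(1-g)$ for real $a,l$.
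\end{proof}

\begin{lemma}\label{T0}
We have $\mathcal T_0\geq0$.
\end{lemma}

\begin{proof}
By \eqref{A}, $A_2\geq D_{12}^2+\delta\alpha_2^2$ and $A_1\geq D_{11}^2+(D_{12}-\rho\alpha_1)^2+\delta\alpha_1^2$. As $\Gamma_1\leq\delta$, it follows that
\[
A_2+\Gamma_1\big[A_1-\psi U-\tfrac14\psi^2(\alpha_1^2+\delta\alpha_2^2)\big]\geq\tfrac34\delta\alpha_2^2 .
\]
Next, $2\delta\bar\eta|sy|\leq\frac34\delta^2\alpha_2^2+\frac43m\bar\eta^2|M|^2$, and $\frac43m\bar\eta^2\leq2$. By \eqref{hor}, the remaining terms dominate the form of Lemma \ref{abs} with
\[
w_+=2,\quad w_-=\tfrac32,\quad w_M=0,\quad w_\beta=k-1,\quad \delta_1=\delta(1-\hat\gamma^2/4),
\]
$\Sigma=k\rho^2\bar\eta$, $c_-=c_1$ and $c_+=c_1-\delta\rho\bar\eta$. Take $l_1=0$ and $l_2=\rho^2\bar\eta$.

For our parameters, $\bar\eta\leq\frac14$ and $(k-1)\bar\eta^2\leq\frac{16}9\delta$. Also $\hat\gamma\leq\min\{1,\frac14+\delta\}$, and both $\bar\eta-\delta\bar\eta'$ and $\delta\bar\eta'+\delta\hat\gamma/2$ are at most $2h/3$. Hence $|c_+|,|l_2-c_-|\leq2h/3$, and $I_2+I_3\leq\frac{14}{27}\delta$. Separating $\delta\le\frac19$ from $\delta\geq\frac19$, we find $(k-1)\bar\eta^2/\delta+\hat\gamma^2\leq1.91$; for $n\geq17$ use $(k-1)\bar\eta^2\le\frac89\delta$. So $I_1+I_2+I_3\le\delta_1$. Finally $c_-\leq\frac38$, so $I_4\geq0$.
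\end{proof}

We split $\mathcal T_1=\mathcal H+\delta\mathcal K$, where
\[
\mathcal H=A_\hh+\gamma\Theta_\hh-2c_0\alpha_\hh\cdot JP+\delta(|P|^2+|R|^2+2\psi JP\cdot R)-\delta(\psi-\mu)\rho\,\alpha_\hh\cdot(R+JP).
\]

\begin{lemma}\label{H}
We have
\begin{equation}\label{Hb}
\mathcal H\geq B|M|^2+\delta\eta(|P|^2+|R|^2)+c_P|P|^2+c_R\sigma^2|R|^2+\tfrac j2|\beta_\hh|^2,
\end{equation}
with equality only if $P=R=0$ and $N=0$. Here
\begin{align*}
B&=2+2\gamma-2\mu_0(1-\tau),& c_P&=\tfrac38\rho^2,& c_R&=\mu_0\tau/23&&(n\leq16),\\
B&=1.9,& c_P&=0.185,& c_R&=\min\{0.096h,\,0.021\}&&(n\geq17).
\end{align*}
\end{lemma}

\begin{proof}
The last two terms of $\mathcal H$ add up to
\[
\delta\eta(|P|^2+|R|^2)+4\delta\psi|Z_+|^2+2\delta\rho(\psi+\mu)\alpha_\hh\cdot Z_++\delta\rho^2\mu|\alpha_\hh|^2 .
\]
Also $|R|^2\leq\frac32|\alpha_\hh|^2+6|Z_+|^2+6|Z_-|^2$. We apply Lemma \ref{abs} with
\[
\Sigma=k\gamma,\quad w_\beta=\tfrac k2,\quad \delta_1=\delta(1+\rho^2\mu),\quad c_-=c_0,\quad c_+=c_0-\delta\rho(\psi+\mu),\quad l_1=\max\{c_0,0\}.
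\]
It is enough to check that $I_1+I_2+I_3<\delta_1$ and $I_4>\frac32c_R\sigma^2$. Strictness allows us to lower $w_\pm$ and $\delta_1$ slightly, and this gives the case of equality.

\emph{The case $n\leq16$.} We use $|P|^2\leq4|Z_+|^2+\frac43|Z_-|^2$ and take
\[
w_+=2+2\gamma+4\delta\psi-\tfrac32\rho^2-6c_R,\qquad w_-=2-2\gamma-\tfrac12\rho^2-6c_R,
\]
$w_M=2\mu_0(1-\tau)$ and $l_2=0.55\mu_0\tau$. Note that $l_1-c_0\leq\delta\dot\eta\leq0.015\mu_0\tau$.

Let $\delta\leq\delta_0$. Then $h=\mu_0\tau\leq\min\{\mu,\tau/4\}$, $\mu-\delta\mu'=h$ and $\eta-\dot\eta\geq2h/3$. Since $1-\rho^3\leq\frac32\delta$, we get
\[
h\le\gamma-l_1\leq h+h^2(1-\tfrac76h-2h^2)\leq1.15h .
\]
Moreover $w_-\geq1.5-2.43\mu$, $w_+\geq0.5+1.73h+3.8h^2$ and $\psi+\mu\leq1.06$. Therefore
\[
I_1\leq0.766\,\delta,\qquad I_2\leq(0.213+0.58\mu)\delta,\qquad I_3\leq(0.001+0.27\mu)\delta .
\]
The sum is less than $\delta(1+\frac{15}{16}\mu)\le\delta_1$. From $l_1\leq h(1-\tau)$ we get $l_1^2/w_M\leq h/8$ and $c_-(l_1+l_2)/w_-\leq0.078h$. As $\kappa'\leq\kappa/0.98$, this gives $I_4\geq0.135h\kappa>\frac32c_R\sigma^2$.

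Let $\delta\geq\delta_0$. Then $l_1=0$, $c_-\le0$, and $I_4\geq0.55\mu_0\kappa>\frac32c_R\sigma^2$. The quantities $\gamma$, $w_\pm$ and the bound $\delta(\psi+\mu)+0.015\mu_0$ for $|c_+|$ are affine in $\delta$. So the resulting bound for $I_1+I_2+I_3$ is convex in $\delta$, while $\delta_1$ is concave. The point $\delta=\delta_0$ has been checked. At $\delta=1$ the bound is at most $0.58+0.05+0.21<1$.

\emph{The case $n\geq17$.} Here $\gamma\leq0.16$. We use $|P|^2\le2|Z_+|^2+2|Z_-|^2$ and take $w_+=1.5$, $w_-=1.18$, $w_M=0.1$ and $l_2=h/2$. We have
\[
0\le\Sigma-2l_1\leq k\mu-2\delta\mu'+(k+1)\delta\psi\leq h\Big(\psi\frac{2k-5/3}{\sqrt{3k-5}}+\eta(k+1)h_1\Big)\leq h\Big(2\sqrt{k/3}+\frac12\Big).
\]
Thus $I_1\leq\frac23\delta$. From $l_1-c_0\leq0.047h$ we get $I_2\leq0.26\delta$ and $I_3\leq0.03\delta$. Finally, $l_1\leq\min\{h/2,\,0.0083\}$ and $\kappa'\leq2\kappa$ give $I_4\geq0.3h\kappa>\frac32c_R\sigma^2$.
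\end{proof}

\subsection{The radial block}
Set $\tilde D=D_{22}-y$, $\beta_*=(\beta_1,\beta_2)$ and
\[
Q_1=D_{11}^2+(D_{12}-\rho\alpha_1)^2+\delta\alpha_1^2+\tfrac12D_{12}^2,\qquad Q_2=\tilde D^2+\delta\alpha_2^2+\tfrac12D_{12}^2+|R|^2,
\]
\[
\mathcal A=Q_1+Q_2-|R|^2+(k-1)|\beta_*|^2,\qquad \bar\Theta=2\det D+k(\beta_1\alpha_2-\beta_2\alpha_1)-2U .
\]
Then
\[
\mathcal K=\mathcal A+\psi\bar\Theta+2\dot\eta U+2(\psi-\mu)sy .
\]
The definition of $\alpha_2$ can be written as
\begin{equation}\label{r2}
\kappa\alpha_2=p\tilde D-qD_{12}+R\cdot e' .
\end{equation}
Put $\omega=(1-g)/(1+g)$ and $\Lambda=\min\{1+2h+2\delta,\,11/4\}$. Note that $\rho^2\delta/\Lambda\leq1/11$.

\begin{lemma}\label{elem}
We have
\begin{gather}
\omega\sqrt{1+q^2}\leq\frac{1-p^2}{1+p^2}\leq1.21\kappa,\qquad \Lambda\omega^2(p^2+2q^2)\leq\kappa^2,\label{e1}\\
\Big(\delta+\frac{\omega^2}{1.47}\Big)\alpha_2^2\leq Q_2,\qquad \sigma^2(1+q^2)\alpha_2^2\leq\frac{1.1}hQ_2 .\label{e2}
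\end{gather}
\end{lemma}

\begin{proof}
The first inequality follows from $1-g\leq(1-p^2)(1-q^2)$ and $\kappa\geq1-|p|$. By \eqref{r2}, $Q_2\geq(\delta+\kappa^2/(1+q^2))\alpha_2^2$. Together with $\sigma^2\leq2\kappa(1-q^2)$, this gives \eqref{e2}.

For the second inequality in \eqref{e1}, first let $p=\sqrt g$. Then
\[
\frac{\kappa^2}g\geq\frac{\omega(\delta+\omega)}{1-\omega}=\omega^2\Big(\frac\delta\omega+\frac{1+\delta}{1-\omega}\Big)\geq\Lambda\omega^2 .
\]
In general we need $(1-\rho p)^2+\Lambda\omega^2p^2\geq2g\Lambda\omega^2$ for $|p|\leq\sqrt g$. If $\rho\sqrt g\geq\frac12$, the left side is decreasing in $p$ on this interval, and we are done. Otherwise, its minimum over $\mathbb R$ is $\Lambda\omega^2/(\rho^2+\Lambda\omega^2)$. This suffices, since $g\omega^2\le0.0902$ and so $g(\rho^2+\Lambda\omega^2)\leq\frac12$.
\end{proof}

Let
\[
\chi=\frac{\rho p}{2+kg-2\rho p},\qquad c_k=\frac1{2\sqrt{2k}-2},\qquad K=kc_k,\qquad \tilde\psi=\psi+2\chi\dot\eta,\qquad \tilde\mu=\mu+2\chi\dot\eta .
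\]
Maximizing in $p$ and $g$ gives $|\chi|\leq c_k$ and $|\chi|\leq1/k+c_k\omega$. Hence, with
\[
\eta_*=\eta-2c_k\dot\eta,\qquad \psi_*=1-\eta_*,\qquad \mu_*=\mu+2c_k\dot\eta,
\]
we have $0\leq\tilde\psi\leq\psi_*$ and $|\tilde\mu|\leq\mu_*$. Finally, set $\iota=\delta\dot\eta^2/\eta_*$ and
\[
M_*=\frac{Me_\hh\cdot e_\hh}{1-g},\qquad W=s+2M_*,\qquad \mathsf S=s+\omega W+\frac{j\,\beta_\hh\cdot e_\hh}{1+g},
\]
\[
\Xi=(P\cdot e+R\cdot e',\ R\cdot e-P\cdot e')+\mathsf S\,(p,q)\in\mathbb R^2 .
\]
Observe that $|M_*|\leq|M|$, $s^2\leq m|M|^2$ and $W^2\leq(m+8)|M|^2$.

\begin{lemma}\label{K}
For every $\epsilon\in(0,1)$,
\[
\begin{split}
\delta\mathcal K+\delta\eta|R|^2\geq{}&\delta\eta_*\big[(1-\epsilon)Q_2+(k-1)|\beta_*|^2\big]+\delta\tilde\psi\big(|\Xi|^2+\mathsf S^2+j\beta_*\cdot\Xi\big)\\
&-2\delta y\big[\tilde\psi(\mathsf S-s)+\tilde\mu s\big]\\
&-\iota(4+3K^2)\sigma^2|R|^2-\iota\Big(\frac{32}3+8K^2+\frac{2.4K^2}{\epsilon h}\Big)|P|^2 .
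\end{split}
\]
\end{lemma}

\begin{proof}
Let $\mathbf x=\Xi-\mathsf S(p,q)$. Then $(\beta_1+\alpha_2,\beta_2-\alpha_1)=(p,q)\tr D+\mathbf x$, and the equation $\tr(Ab)=0$ reads
\[
2y=(1+g)(\tr D+\mathsf S)+(p,q)\cdot(2\mathbf x+j\beta_*).
\]
Expanding the squares, we find
\[
\mathcal A+\bar\Theta=(\tr D-y)^2-y^2+|(p,q)\tr D+\mathbf x|^2+j\beta_*\cdot((p,q)\tr D+\mathbf x).
\]
By the equation this equals $-(1+g)\mathsf S\tr D+|\mathbf x|^2+j\beta_*\cdot\mathbf x$. Using the equation once more,
\[
\mathcal A+\bar\Theta+2sy=|\Xi|^2+\mathsf S^2+j\beta_*\cdot\Xi-2y(\mathsf S-s).
\]
With $\mathcal E=U-\chi\bar\Theta$ we have
\begin{equation}\label{Kid}
\mathcal K=(1-\tilde\psi)\mathcal A+\tilde\psi(\mathcal A+\bar\Theta+2sy)-2\tilde\mu sy+2\dot\eta\,\mathcal E .
\end{equation}
The number $\chi$ was chosen so that $\det D$ cancels in $\mathcal E$. Explicitly,
\[
\mathcal E=(v_1D_{11}-k\chi qD_{12})R\cdot e'+k\chi\alpha_1R\cdot e-v_1D_{12}P\cdot e'+k\chi(qD_{22}P\cdot e'-\alpha_2P\cdot e),
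\]
where $v_1=\rho(2+kq^2)/(2+kg-2\rho p)\in[0,\frac43]$ and $|k\chi q|\leq\frac23$. Since $Q_1\geq D_{11}^2+\frac12D_{12}^2$ and $Q_1\geq\frac13\alpha_1^2$, the first three terms are bounded by
\[
\sqrt{Q_1}\Big(\sqrt{8/3+3K^2}\;\sigma|R|+\sqrt{32/9}\;|P|\Big).
\]
By \eqref{e2}, the last term is bounded by
\[
K|P|\big(\tfrac12|\tilde D|+\sigma\sqrt{1+q^2}\,|\alpha_2|\big)\leq K|P|\sqrt{2.4Q_2/h}.
\]
We conclude by the Cauchy-Schwarz inequality, spending $\delta\eta_*(Q_1+\epsilon Q_2)$.
\end{proof}

In each case below we show that
\begin{equation}\label{goal}
\mathcal T_1\geq(\text{a positive number})\,|M|^2+(\text{the deficit in \eqref{Hb}}).
\end{equation}
This proves Proposition \ref{point}. Indeed, if $\mathcal T_1=0$, then $M,N,P,R$ vanish. Then \eqref{Kid} gives $\mathcal A=0$, so $D=0$.

\subsection{The case $k=2$}
Here $j=0$ and $K=1$. For $\delta\leq\delta_0$ we have $\eta_*=\frac23\eta_0\tau$ and $\iota\leq\frac2{27}\eta_0\mu_0h$. For $\delta\geq\delta_0$ we have $\eta_*=\eta_0(1-\delta_0/(3\delta))$ and $\iota\leq\eta_0\delta_0^2/(24\delta)$. So $7\iota\leq c_R$, and Lemma \ref{H} pays for the term $\sigma^2|R|^2$ in Lemma \ref{K}. What is left of the coefficient of $|P|^2$ is at least
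\[
C_P=\delta\eta+\tfrac38\rho^2-\iota\big(18.7+2.4/(\epsilon h)\big).
\]
We check below that $C_P>0$.

Put $\eta_{**}=(1-\epsilon)\eta_*$ and $Z=\omega W/\kappa$, so that $\mathsf S=s+\kappa Z$. By \eqref{r2},
\[
y(\mathsf S-s)=\rho Z\,(p\tilde D-qD_{12}+\Xi_1-p\mathsf S-P\cdot e).
\]
Insert this in Lemma \ref{K} and complete the squares in $\alpha_2,\tilde D,D_{12},\Xi_1$ and $P$. Since $\mathsf S+\rho pZ=s+Z$, we see that \eqref{goal} follows from
\begin{equation}\label{loss}
\frac{\rho^2}{\eta_{**}}\Big[\mu_*^2s^2+\delta\psi_*^2(p^2+2q^2)Z^2\Big]+\delta\tilde\psi F<B|M|^2\qquad(M\neq0),
\end{equation}
where
\[
F=\rho^2\Big(1+p^2+\frac{\delta\tilde\psi\sigma^2}{C_P}\Big)Z^2-(s+Z)^2 .
\]

\emph{Dimension $n=2$.} Take $\epsilon=\frac1{16}$. We claim that
\begin{equation}\label{CP}
C_P\geq3\rho^2\delta\psi_*/(1+3\delta).
\end{equation}
If $\delta\leq\frac1{16}$, the term subtracted in $C_P$ is at most $0.2$, and $\rho^2(\frac38-\frac{3\delta}{1+3\delta})>0.203$. If $\delta\geq\frac1{16}$, that term is at most $1/(140\delta)$. Using $\eta\geq\frac5{24}$ and $\psi_*\leq\frac56$, the claim then reduces to $140\delta(9-37\delta+48\delta^2)\geq24+72\delta$. This holds because the bracket is always at least $1.86$, and at least $5$ when $\delta\leq0.13$.

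Now $|M|=|s|$ and $Z=u_1s$ with $0\leq u_1\leq3\omega/\kappa$. By \eqref{e1}, $u_1\sigma^2\leq6(1-|p|)$, and $v=\rho|p|u_1$ satisfies $v^2\leq9\rho^2/\Lambda\leq9$. So \eqref{CP} gives
\[
F/s^2\leq v^2+\tfrac13u_1^2\sigma^2-2u_1-1\leq v^2-2v-1\leq\tfrac29v^2\leq2\rho^2/\Lambda .
\]
Thus \eqref{loss} follows from
\begin{equation}\label{n2}
\rho^2\big[\mu_*^2+\delta\psi_*(9-7\eta_*)/\Lambda\big]<\tfrac{15}{16}\eta_*B .
\end{equation}

For $h\leq\frac14$ we have $\eta_*=\frac23h$, $\mu_*=\frac83h-6h^2$ and $B\geq\frac32+6h-8h^2$. Clearing the denominator, one finds $\rho^2\psi_*(9-7\eta_*)/\Lambda\leq9-28h+32h^2$. So \eqref{n2} follows from
\[
1.5-19.78h+88h^2-108.8h^3>0 .
\]
The minimum of this cubic on $[0,\frac14]$ exceeds $0.14$.

For $\delta\geq\frac1{16}$ we have
\[
\eta_*=\frac14-\frac1{192\delta},\quad \mu_*=\frac14+\frac1{384\delta},\quad B\geq\frac52+\delta,\quad \delta\psi_*(9-7\eta_*)\leq5.44\delta+0.069 .
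\]
The function $\frac{15}{16}\eta_*(\frac52+\delta)$ is increasing and concave. It exceeds $0.40$ at $\delta=\frac1{16}$ and $0.59$ at $\delta=\frac14$. For $\delta\geq\frac14$, the left side of \eqref{n2} is at most $0.57$, by $\rho^2\delta/\Lambda\leq\frac1{11}$. For $\delta\leq\frac14$ it is at most $0.08+0.25+0.9\delta$, because
\[
0.181+0.5h-3.971h^2+1.8h^3+7.24h^4>0 .
\]
This proves \eqref{n2}.

\emph{Dimensions $3\leq n\leq16$.} Take $\epsilon=\frac1{10}$. The term subtracted in $C_P$ is at most $0.172$ for $\delta\leq\delta_0$, and at most $0.1\delta_0/\delta$ for $\delta\geq\delta_0$. Hence $\delta\psi_*/C_P\leq1$ for $\delta\leq\frac12$, and $\delta\psi_*/C_P\leq1.7$ for $\delta\geq\frac12$.

Put $u_0=\omega/\kappa\leq1.21$. Then $s+Z=(1+u_0)W-2M_*$ and $u_0^2\leq0.3(1+u_0)^2$. Maximizing $F$ over $W$ gives $F\leq6\rho^2M_*^2$ in both ranges of $\delta$. By \eqref{e1}, it remains to show that
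\begin{equation}\label{n3}
\tfrac{10}9(J_1+J_2)+6\rho^2\delta\psi_*<B,\qquad J_1=\frac{m\mu_*^2}{\eta_*},\qquad J_2=\frac{(m+8)\rho^2\delta\psi_*^2}{\eta_*\Lambda}.
\end{equation}

Let $\delta\leq\delta_0$. Then $J_1=\frac32\mu_0\tau\,[2+\frac23m-(1+\frac m2)\tau]^2$. For $m=2$, the left side of \eqref{n3} is at most $5.371\tau-5.09\tau^2+1.452\tau^3$, while $B\geq1.6+1.2\tau-0.4\tau^2$. The difference exceeds $0.4$ on $[0,1]$. For $m\geq3$ we have $B\geq2-1/m$. Maximizing each term in $\tau$, we bound the left side of \eqref{n3} by
\[
\frac{10}9\Big[\frac{16(m+3)^3}{243\,m(m+2)}+\frac{m+8}{3m^2}\Big]+\frac1{m^2}.
\]
This is convex in $m$. It is less than $1.62$ at $m=3$ and less than $1.72$ at $m=15$, so it is less than $2-1/m$.

Let $\delta\geq\delta_0$. Then $J_1$ decreases in $\delta$, and $\delta\psi_*^2/\eta_*\leq(1-\eta_0)^2(\delta+\frac53\delta_0)/\eta_0$. This gives the following upper bounds for $(J_1,J_2)$:
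\[
\begin{array}{c|cc}
&\delta_0\le\delta\leq3\delta_0&\delta\geq3\delta_0\\ \hline
m=2&(0.54,\ 0.91)&(0.28,\ 1.14)\\
3\leq m\leq15&(0.62,\ 0.72)&(0.26,\ 1.07)
\end{array}
\]
So $\frac{10}9(J_1+J_2)\leq1.62$. Since $B\geq2+2\mu_0+2\delta(1-\eta_0-\mu_0)$, we also have $B-6\rho^2\delta\psi_*\geq1.63$. This proves \eqref{n3}.

\subsection{The case $n\geq17$}
Here $c_k\leq0.345$, $\eta_*=\eta(1-c_k\psi)$ and $\psi_*=\psi(1+c_k\eta)$. Take $\epsilon=\frac1{12}$. We use the following bounds, obtained by maximizing over $k\geq3$ with $m=4(k-1)^2$:
\begin{gather*}
K^2h_1\leq0.101,\qquad jh_1\leq0.112,\qquad \frac{j^2h_1}{k-1}\leq0.087,\qquad (m+8)h_1^2\leq0.211,\\
\frac{j^2h_1^2}{k-1}\leq0.0046,\qquad \frac{j^3h_1^2}{k-1}\leq0.01,\qquad \frac{(m+3)j^2h_1^2}{k-1}\leq\frac{27}{64}.
\end{gather*}
Put $\mathsf G=(1+c_k\eta)^2/(1-c_k\psi)$. Then $\mathsf G\leq1.81$, $\psi\mathsf G\leq1.53$ and $\delta\psi_*^2/\eta_*=hh_1\psi\mathsf G=h_1^2\eta\mathsf G$. Also $\iota\leq\min\{0.0422hh_1,\ h_1^2/4\}$.

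Firstly, we absorb the term $j\beta_*\cdot\Xi$ of Lemma \ref{K} by $\eta_*(k-1)|\beta_*|^2$. The cost is $\iota'|\Xi|^2$, where
\[
\iota'=\frac{\delta\psi_*^2j^2}{4(k-1)\eta_*}\leq\min\{0.0334h,\ 0.0021\}.
\]
Since $|\Xi|\leq\sigma|R|+|P|+\sqrt{m+3}\,|M|+\frac j2|\beta_\hh|$, we have
\[
|\Xi|^2\leq2\sigma^2|R|^2+8|P|^2+3(m+3)|M|^2+6j^2|\beta_\hh|^2 .
\]
Together with the last line of Lemma \ref{K}, the total coefficients of $\sigma^2|R|^2$ and $|P|^2$ do not exceed $c_R$ and $c_P$. Of the terms in \eqref{Hb}, there remain at least $(1.9-0.574\eta)|M|^2$ and $0.47j|\beta_\hh|^2$.

Secondly, \eqref{e2} gives $\sigma^2\alpha_2^2/(1+g)^2\leq\omega\alpha_2^2\leq0.61Q_2/h$. Therefore
\[
2\delta|y|\,\tilde\psi\,\frac{j\sigma|\beta_\hh|}{1+g}\leq0.47j|\beta_\hh|^2+0.264\psi\,\delta\eta_*Q_2 .
\]

Thirdly, by $|\chi|\leq1/k+c_k\omega$, we have $|\tilde\psi\omega W+\tilde\mu s|\leq(C_1\omega+C_2)|M|$ with
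\[
C_1=\sqrt{m+8}\,\psi(1+2c_k\eta),\qquad C_2=\sqrt m\,(\mu+\eta\psi/k)\leq\eta\max\{2\psi,\ 1.46\psi+0.25\}.
\]
By \eqref{e2} and the Cauchy-Schwarz inequality, \eqref{goal} follows from
\[
\frac{C_2^2+1.47\delta C_1^2}{\eta_*}<\Big(\frac{11}{12}-0.264\psi\Big)(1.9-0.574\eta).
\]
The right side is concave in $\eta$ and exceeds $1.2$ at $\eta=0$ and $\eta=1$. The left side is at most
\[
\frac{\eta}{1-0.345\psi}\Big[\max\{2\psi,\ 1.46\psi+0.25\}^2+0.311(1+0.69\eta)^2\Big],
\]
which is less than $1.1$ for $0\leq\eta\leq1$. This completes the proof of Proposition \ref{point}. \qed

\section{Proofs of Theorems \ref{th1} and \ref{th2}}

Solutions of \eqref{eq} belong to $C^{2,\alpha}_{\rm loc}\cap W^{3,2}_{\rm loc}$. All three theorems end with the same step.

\begin{lemma}\label{end}
Let $u>0$ solve \eqref{eq} in a connected open set $\Omega$, and let $\{u\geq t\}$ be compact in $\Omega$ for all $t>0$. Suppose that all small $t>0$ are regular values, and that $\mathcal D(t)=0$ for almost every regular value. Then $\Omega$ is a geodesic ball or the whole space, and $u$ is a strictly decreasing function of the distance to a point $c$. In the first case $c$ is the center.
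\end{lemma}

\begin{proof}
By continuity, $\mathcal D(t)=0$ for all regular values. Follow one boundary component of $\{u>t\}$ while $t$ runs through a small interval of such values. By Theorem \ref{mono}, these components are spheres on which $|\nabla u|$ is constant. So they are parallel, and hence have a common center $c\in\Omega$. Thus $u$ is radial in an open annulus.

Let $\mathsf K$ be a Killing field vanishing at $c$. Then $\mathsf Ku$ vanishes in the annulus, and locally $|\Delta_{\mathbb B}\mathsf Ku|\leq C|\mathsf Ku|$. By unique continuation \cite{Ar}, $\mathsf Ku=0$ in $\Omega$. Since the sets $\{u\ge t\}$ are compact, every sphere about $c$ which meets $\Omega$ lies in $\Omega$, and $u$ is constant on it. So $\Omega$ is a ball about $c$ or the whole space.

Almost every value of the radial function $u$ is regular. The components of the corresponding superlevel sets are balls, so $u$ is nonincreasing. By uniqueness for the radial equation, $u$ is not constant on any interval.
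\end{proof}

\textbf{Proof of Theorem \ref{th1}.}
Let $o$ be the center of $\Omega$, let $R_0$ be its radius, and put $d_o=d(o,\cdot)$. We have $u\in C^{2,\alpha}(\overline\Omega)$. If $f(0)\geq0$, then $\partial u/\partial d_o<0$ on $\partial\Omega$ by Hopf's lemma. If $f(0)<0$, then $\partial^2u/\partial d_o^2=-f(0)>0$ at every boundary point where the gradient vanishes. In both cases $\partial u/\partial d_o<0$ at the interior points close to $\partial\Omega$. So all small $t>0$ are regular values.

Apply \eqref{int} with $t_0=0$ to $u_\varepsilon=u+\varepsilon(\cosh^2R_0-\cosh^2d_o)$. Since $X(o)=0$, Lemma \ref{V}(iii) gives $V_\Omega=0$, so $\Phi(0)=0$. Also $\Delta_{\mathbb B}u_\varepsilon+f(u_\varepsilon)=O(\varepsilon)$. Letting $\varepsilon\to0$ and using Fatou's lemma, we obtain $\mathcal D(t)=0$ for almost every regular value of $u$. Lemma \ref{end} completes the proof. \qed

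\medskip

\textbf{Proof of Theorem \ref{th2}.}
Let $E_t=\{u>t\}$. For small $t>0$ we have $|\nabla u|\geq a_0/2$ on $\partial E_t$. So $t$ is regular and
\[
\frac{a_0}2|\partial E_t|\leq\int_{\partial E_t}|\nabla u|=\int_{E_t}f(u)\,dV\leq C .
\]
By Lemma \ref{V}(i),
\[
\Phi(t)=\int_{\partial E_t}(|\nabla u|^2-a_0^2)V_{E_t}\longrightarrow0\qquad\text{as }t\to0 .
\]
By \eqref{int}, $\mathcal D$ vanishes at almost every regular value, and Lemma \ref{end} applies. \qed

\section{Proof of Theorem \ref{th3}}

Take $o=0$ and write $a=a_\lambda$, $d_o=d(o,\cdot)$, $\mathsf C_\beta=\cosh^{-\beta}d_o$ and $E_t=\{u>t\}$. By \eqref{int} and Lemma \ref{end}, it is enough to show that small values $t$ are regular and that $\Phi(t)\to0$ as $t\to0$.

\begin{lemma}\label{asy}
For small $t$, the set $E_t$ is given in polar coordinates by $d_o<a^{-1}\log(1/t)+R_t(\theta)$, with $R_t$ bounded in $C^2(\mathbb S^{2n-1})$. Moreover $|\nabla u|=(a+o(1))t$ uniformly on $\partial E_t$.
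\end{lemma}

\begin{proof}
Let $\mathsf L=-\Delta_{\mathbb B}-\lambda-\mathsf W$, where $\mathsf W=O(\mathsf C_{a\varepsilon_0})$. We have
\[
-\Delta_{\mathbb B}\mathsf C_\beta=\beta(2n-\beta)\mathsf C_\beta+\beta^2\mathsf C_{\beta+2}.
\]
Outside a large ball, $\Psi(\cdot,o)^{1/2}\mathsf C_a$ is a positive supersolution of $\mathsf L$. So the comparison principle holds there for functions which are $O(\mathsf C_a)$. For $0<\varepsilon<\min\{2,a\varepsilon_0\}$, we also have there
\[
\pm\mathsf L(\mathsf C_a\mp\mathsf C_{a+\varepsilon})\geq C^{-1}\mathsf C_{a+\varepsilon}.
\]
Taking $\mathsf W=f_1(u)/u$, we get $u\geq C^{-1}\mathsf C_a$.

Let $u_s$ be the composition of $u$ with the flow of a Killing field $\mathsf K$ of bounded norm which vanishes at $o$. By \eqref{f1}, $u_s-u$ solves an equation $\mathsf Lv=0$, so $|u_s-u|\leq C|s|\mathsf C_a$. Then $u_s+u_{-s}-2u$ solves an equation $\mathsf Lv=O(s^2\mathsf C_{a+\varepsilon})$, so it is $O(s^2\mathsf C_a)$. With interior estimates we obtain
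\[
|\nabla u|+|\nabla^2u|+|\mathsf Ku|+|\nabla\mathsf Ku|+|\mathsf K^2u|\leq Cu .
\]
In particular, the tangential part of $\Delta_{\mathbb B}u$ is $O(e^{-2d_o}u)$. Along each ray, $v=e^{ad_o}u$ is bounded above and below and satisfies $v''-2(a-n)v'=O(e^{-\varepsilon d_o})$. Hence $v'\to0$ uniformly. The lemma now follows from the implicit function theorem.
\end{proof}

\begin{lemma}\label{ball}
For small $t$ we have $V_{E_t}\geq-C$, with $C$ independent of $t$.
\end{lemma}

\begin{proof}
By Lemma \ref{V}, it suffices to find, for each $x_0\in\partial E_t$, an inscribed ball touching at $x_0$ whose center lies within a bounded distance of $o$.

We use the Euclidean coordinates of the ball model. By Lemma \ref{asy},
\[
\partial E_t=\{1-|x|^2=\varepsilon F(x)\},\qquad \varepsilon=t^{2/a},
\]
where $F$ and $1/F$ are uniformly bounded in $C^2$ of the closed unit ball. Fix a large constant $K_0$. Let $v_0$ be the Euclidean gradient of $\sqrt F-K_0\varepsilon F/2$ at $x_0$, and consider the complex affine function
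\[
\ell(x)=\sqrt{F(x_0)}+(x-x_0,\,v_0-K_0x_0).
\]
On $\partial E_t$ we have
\[
2\operatorname{Re}(x_0-x,x_0)=|x-x_0|^2+\varepsilon(F(x)-F(x_0)).
\]
So Taylor's formula gives $\operatorname{Re}\ell\geq\sqrt F$ on $\partial E_t$, if $K_0$ is large and $\varepsilon$ is small. Since $\ell$ is uniformly Lipschitz, $\operatorname{Re}\ell\geq C^{-1}$ on the whole unit ball. Hence $\ell=\ell(0)(1-(x,c))$ with $|c|\leq1-C^{-1}$.

The set $\{1-|x|^2>\varepsilon|\ell|^2\}$ is a geodesic ball with center $c$. It contains $o$, it does not meet $\partial E_t$, and it has $x_0$ on its boundary. This is the required ball.
\end{proof}

Since $V_{E_t}$ has mean zero, Lemmas \ref{asy} and \ref{ball} give
\[
\int_{\partial E_t}|V_{E_t}|\leq C|\partial E_t|\leq Ct^{-2n/a}\leq Ct^{-2},
\]
where we used $a\geq n$. Therefore
\[
\Phi(t)=\int_{\partial E_t}(|\nabla u|^2-a^2t^2)V_{E_t}=o(t^2)\,O(t^{-2})\longrightarrow0 .
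\]
This completes the proof of Theorem \ref{th3}. \qed

\end{document}
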